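\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Def}{Definition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Prop}{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}{Remark}

\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{On spanning trees with logarithmic average stretch}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We prove the conjecture of Alon, Karp, Peleg, and West that every connected weighted graph on $n$ vertices has a spanning tree of average stretch $O(\log n)$.
\end{abstract}

\section{Introduction}

Alon, Karp, Peleg, and West~\cite{akpw} showed that every connected multigraph with $n$ vertices and positive edge lengths has a spanning tree of average stretch at most $\exp\bigl(O(\sqrt{\log n\log\log n})\bigr)$. Here the {\em stretch} of an edge is the distance between its ends in the tree divided by its length. They also proved a lower bound of order $\log n$, valid already for square grids, and conjectured that this is the true order.

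By the minimax theorem, the problem is equivalent to finding a random spanning tree which increases each distance only slightly in expectation. We use the following slightly more general notation.

\begin{Def}
  For integers $n\geq k\geq 2$, let $s(n,k)$ be the least real $s$ such that the following holds. For every connected graph $G=(V,E)$ with $n$ vertices and positive edge lengths, and for every set $K$ of $k$ vertices, some random spanning tree $T$ of $G$ satisfies $\mathbb E\dist_T(u,v)\leq s\cdot\dist_G(u,v)$ for all $u\in K$ and $v\in V$. Put $s(n)=s(n,n)$.
\end{Def}

In these terms, the conjecture says that $s(n)=O(\log n)$. Attaching pendant vertices to the examples from~\cite{akpw}, we see that
\begin{equation}
  s(n,k)\geq s(k)\geq c_0\log k
  \label{lower}
\end{equation}
with an absolute constant $c_0>0$.

The first polylogarithmic bound, $s(n)=O(\log^2n\log\log n)$, is due to Elkin, Emek, Spielman, and Teng~\cite{eest}. Abraham, Bartal, and Neiman~\cite{abn} reduced it to $O\bigl(\log n\log\log n(\log\log\log n)^3\bigr)$. Then Abraham and Neiman~\cite{an} introduced petal decompositions and proved that
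\begin{equation}
  s(n)=O(\log n\log\log n).
  \label{upper-an}
\end{equation}
This is the best earlier bound that we know of; see also the discussion in~\cite[Section~2]{bfhl}. For general $k$, Elkin, Filtser, and Neiman~\cite{efn} obtained an upper bound matching~\eqref{lower} up to a power of $\log\log k$. The extra factor in~\eqref{upper-an} comes from Seymour's method~\cite{seymour} of choosing the radius of a cut.

If the tree is only required not to decrease the distances, and need not be a subgraph of $G$, then the answer is known. Improving the results of Bartal~\cite{bartal}, Fakcharoenphol, Rao, and Talwar~\cite{frt} proved the bound $O(\log n)$ in that setting.

We show that~\eqref{lower} is sharp up to a constant factor. The basic tool is the ball-growing argument used by Berlov and Bogdanov~\cite[Lemma~3]{bb} for coloring graphs without short odd cycles. In a chain of growing sets, the ratios of consecutive sizes have a bounded product, so one of them is small; the corresponding set has a small boundary, so one removes it and repeats. (An earlier use of this argument is in~\cite{awerbuch}.) We apply it to the petals of Abraham and Neiman. As in the deterministic construction of~\cite{frt}, we start each chain from a heavy ball, so that the logarithms of the ratios telescope. The new ingredients are the weighting of vertices by their distance from the root, the rule~\eqref{rule} which selects the place and the scale of the next cut simultaneously, and the way of sharing the cost of this cut.

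Section~2 describes the recursive construction of the tree and estimates the cost of one step. Section~3 sums these estimates. The outcome (see Theorem~\ref{main}) is that
$$
  s(n,k)\leq 2^{24}\log_2(4k)
$$
whenever $n\geq k\geq2$; the case $k=n$ is the conjecture. In addition, our trees increase the distances from a prescribed vertex by a factor of at most~4. We have not tried to optimize the constants.

\section{Recursive splitting}

From now on, $G=(V,E)$ is a finite connected graph with positive edge lengths, and all logarithms are binary. We may assume that $G$ is simple, since deleting the loops and keeping one shortest edge from each parallel class does not change the distances. The subgraph induced by $X\subseteq V$ is written as $G(X)$. If $x,y$ are vertices of a path $P$, then $P[x,y]$ is the subpath between them.

A {\em cluster} is a triple $(X,o,P)$, where $G(X)$ is connected, $o\in X$ is a vertex called the {\em root}, and $P$ is a shortest path in $G(X)$ starting at $o$ (possibly consisting of $o$ alone). The {\em reduced length} of an edge of $G(X)$ is half of its length if the edge belongs to $P$, and its full length otherwise. Let $\rho$ be the distance in $G(X)$ with respect to the reduced lengths, and call $d(z)=\rho(o,z)$ the {\em depth} of $z\in X$. The symbol $\dist$ always refers to the original lengths. Thus
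\begin{equation}
  \tfrac12\dist_{G(X)}(y,z)\leq\rho(y,z)\leq\dist_{G(X)}(y,z),
  \label{compare}
\end{equation}
and so $P$ is also a $\rho$-shortest path. A spanning tree $T$ of $G(X)$ is {\em admissible} for the cluster if it contains $P$ and $\dist_T(o,z)\leq4d(z)$ for all $z\in X$.

Take a vertex $t\in X\setminus\{o\}$, the {\em target}, and put $R=d(t)$. Choose a $\rho$-shortest path $\Pi$ from $o$ to $t$ whose intersection with $P$ is a common initial subpath. (To get one, take any $\rho$-shortest path, and replace its part up to its last vertex on $P$ by a subpath of~$P$.) For $z\in X$ and real $r$, put
$$
  g(z)=\max_{p\in\Pi}\bigl(2d(z)-d(p)-2\rho(p,z)\bigr),
  \qquad
  W(r)=\{z\in X: g(z)\geq r\}.
$$
A vertex $p$ at which the maximum is attained is a {\em witness} for $z$. The sets $W(r)$ are the {\em petals} of~\cite{an}; they grow as $r$ decreases. Their properties follow from the triangle inequality.

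\begin{Prop}
  \label{basic}
  Let $y,z\in X$, and let $p$ be a witness for $z$.

  {\rm(a)} We have $g(z)\leq\min\{d(z),d(p)\}$. If $z\in\Pi$, then $g(z)=d(z)$.

  {\rm(b)} We have $|g(y)-g(z)|\leq4\rho(y,z)$.

  {\rm(c)} If $y$ lies on a $\rho$-shortest path from $o$ to $z$, then $g(y)\leq g(z)$.

  {\rm(d)} If $y$ lies on a $\rho$-shortest path from $p$ to $z$, then $g(y)\geq g(z)$.
\end{Prop}

\begin{proof}
Write $\varphi(a,z)=2d(z)-d(a)-2\rho(a,z)$. The inequality $\rho(p,z)\geq|d(z)-d(p)|$ gives the first claim of~(a), and then $\varphi(z,z)=d(z)$ gives the second one. For every $a\in\Pi$ we have
$$
  \varphi(a,z)-\varphi(a,y)=2\bigl(d(z)-d(y)\bigr)-2\bigl(\rho(a,z)-\rho(a,y)\bigr).
$$
Both differences in parentheses are at most $\rho(y,z)$ in absolute value, which proves~(b). In~(c) the first of them equals $\rho(y,z)$, so the right-hand side is nonnegative for all $a$. In~(d) the second one equals $\rho(y,z)$ for $a=p$, so $g(y)\geq\varphi(p,y)\geq\varphi(p,z)=g(z)$.
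\end{proof}

The next lemma is a version of the construction of Abraham and Neiman~\cite{an}, to whom the idea of halving the lengths along a path is also due. We need it for an arbitrary target, so we give a full proof.

\begin{Lemma}
  \label{split}
  Let $R/2\leq r\leq R$ and $W=W(r)$. Then the sets $X\setminus W$ and $W$ are nonempty, and they can be made into clusters so that

  {\rm(i)} every vertex of $X\setminus W$ keeps its depth;

  {\rm(ii)} the depth of every vertex of $W$ decreases by at least $R/4$;

  {\rm(iii)} any admissible trees for these two clusters can be joined by an edge into an admissible tree for $(X,o,P)$.
\end{Lemma}

\begin{proof}
Let $x$ be the first vertex of $\Pi$ with $d(x)\geq r$, and let $x'$ be the preceding one, so that $d(x')<r\leq d(x)$. By Proposition~\ref{basic}(a), the part of $\Pi$ lying in $W$ is $\Pi[x,t]$. In particular, $t\in W$ and $o\notin W$.

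By Proposition~\ref{basic}(c), every $\rho$-shortest path from $o$ to a vertex of $X\setminus W$ avoids $W$. Hence the vertices of $P$ outside $W$ form an initial subpath $P_0$, and $(X\setminus W,o,P_0)$ is a cluster satisfying~(i).

Let $z\in W$ have a witness $p$. Then $d(p)\geq r$, so $p\in\Pi[x,t]$. By Proposition~\ref{basic}(d), a $\rho$-shortest path from $p$ to $z$ lies in $W$. Together with $\Pi[x,p]$ it forms a walk $Q_z$ from $x$ to $z$ in $G(W)$; thus $G(W)$ is connected. The inequality $g(z)\geq r$ means that
\begin{equation}
  \rho(p,z)\leq d(z)-\frac{d(p)+r}2.
  \label{witness}
\end{equation}
We take $x$ as the root of $W$. The path $P_1$ of this cluster is chosen below, and $d'$ denotes the depth in $(W,x,P_1)$. Let $T$ consist of admissible trees for the two clusters and the edge $x'x$. By~(i), the inequality $\dist_T(o,z)\leq4d(z)$ has to be checked only for $z\in W$.

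\smallskip
{\em Case 1: $x\in P$.} Then $\Pi[o,x]=P[o,x]$, so the part of $P$ lying in $W$ starts at $x$. Let $P_1$ be this part. The reduced lengths in $G(W)$ do not change. Measuring $Q_z$, and using~\eqref{witness} and $d(p)\leq R\leq2r$, we get
$$
  d'(z)\leq d(p)-d(x)+\rho(p,z)\leq d(z)-d(x)+\frac{d(p)-r}2\leq d(z)-\frac{d(x)}2.
$$
This proves~(ii). The tree $T$ contains $P_0$, $x'x$, and $P_1$, hence the whole of $P$. Therefore $\dist_T(o,x)=2d(x)$, and $\dist_T(o,z)\leq2d(x)+4d'(z)\leq4d(z)$.

\smallskip
{\em Case 2: $x\notin P$.} Let $y$ be the last common vertex of $\Pi$ and $P$; then $d(y)\leq d(x')<r$, and no edge of $\Pi[y,t]$ is halved. We claim that $P$ avoids $W$. Suppose that $z\in P\cap W$, and let $p$ be its witness. Since $d(z)\geq r$, the vertex $z$ comes after $y$ on $P$. As $P$ is a shortest path in $G(X)$, the inequality~\eqref{compare} yields
$$
  2\bigl(d(z)-d(y)\bigr)=\dist_{G(X)}(y,z)\leq d(p)-d(y)+2\rho(p,z).
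$$
This says that $g(z)\leq d(y)<r$, a contradiction. So $P=P_0$, and $T$ contains~$P$.

Put $P_1=\Pi[x,t]$. Its length equals $\rho(x,t)$, so by~\eqref{compare} it is a shortest path in $G(W)$. In the new cluster its edges are halved, and no reduced length in $G(W)$ increases. Measuring $Q_z$ again, we get
$$
  d'(z)\leq\frac{d(p)-d(x)}2+\rho(p,z)\leq d(z)-\frac{d(x)+r}2,
$$
which proves~(ii). The edge $x'x$ has length $d(x)-d(x')$, and hence
\begin{align*}
  \dist_T(o,z)&\leq4d(x')+\bigl(d(x)-d(x')\bigr)+4d'(z)\\
  &\leq4d(z)+3d(x')-d(x)-2r\leq4d(z).\qedhere
\end{align*}
\end{proof}

It remains to choose $t$ and $r$. Fix a set $K\subseteq V$ of $k\geq2$ {\em terminals}. A {\em demand} is an ordered pair $q=(u_q,v_q)$ with $u_q\in K$ and $v_q\in V\setminus\{u_q\}$; let $D$ be the set of all demands. For each $q\in D$, fix a number $c_q\geq0$ and a shortest path $\Gamma_q$ from $u_q$ to $v_q$ in $G$, and let $\ell_q$ be the length of this path. For $D'\subseteq D$, write $c(D')=\sum_{q\in D'}c_q$. We look for a spanning tree $T$ with a small value of
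$$
  S(T)=\sum_{q\in D}c_q\,\frac{\dist_T(u_q,v_q)}{\ell_q}.
$$

Put $H=\log(4k)$ and $N=384k^2$; note that $H\leq2k$. As is usual in this subject (cf.~\cite{akpw,eest}), we deal with a polynomial range of lengths at a time. For an integer $j$ and a terminal $z$, put
$$
  D_j=\{q\in D: N^{j-1}<\ell_q\leq N^{j+1}\},
  \qquad
  \mu_j(z)=\frac1k+\frac1{c(D_j)}\sum_{q\in D_j,\ u_q=z}c_q,
$$
where the last term is omitted if $c(D_j)=0$. Then
\begin{equation}
  \mu_j(z)\geq\frac1k,\qquad\sum_{z\in K}\mu_j(z)\leq2,\qquad\sum_jc(D_j)=2c(D).
  \label{mu}
\end{equation}

Call a cluster {\em final} if it contains no terminals except, possibly, its root. Suppose that $(X,o,P)$ is not final, and let $\Delta>0$ be the largest depth of a terminal in it. The {\em level} of the cluster is the integer $j$ with $N^j<\Delta\leq N^{j+1}$. Define the {\em weight} of a set $Y\subseteq X$ by
$$
  w(Y)=\sum_{z\in Y\cap K}\mu_j(z)\,d(z).
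$$
For every terminal $z\in X\setminus\{o\}$, put
$$
  B(z)=\Bigl\{y\in X:\rho(y,z)\leq\frac{d(z)}{16}\Bigr\},
  \qquad
  h(z)=1+\Bigl\lfloor\log\frac{w(X)}{w(B(z))}\Bigr\rfloor.
$$
Since $z\in B(z)$, we have $w(B(z))\geq d(z)/k>0$, and $h(z)$ is a positive integer. As the target we choose a terminal $t\in X\setminus\{o\}$ such that
\begin{equation}
  \frac{h(t)}{d(t)^2}\leq\frac{h(z)}{d(z)^2}
  \qquad\text{for all terminals } z\in X\setminus\{o\}.
  \label{rule}
\end{equation}
As before, $R=d(t)$. A terminal $z$ of depth $\Delta$ has $h(z)\leq H$, because $w(X)\leq2\Delta$ and $w(B(z))\geq\Delta/k$. Substituting it into~\eqref{rule} and using $R\leq\Delta$, we obtain
\begin{equation}
  \frac{h(t)}R\leq\frac{HR}{\Delta^2}\leq\frac H\Delta.
  \label{scale}
\end{equation}

We say that a petal $W$ {\em separates} a demand $q$ if the path $\Gamma_q$ lies in $G(X)$ and meets both $W$ and $X\setminus W$. A demand is {\em short} for our cluster if $\ell_q\leq\Delta/(48H)$. The {\em cost} of $W$ is the sum of $c_q\,d(u_q)/\ell_q$ over all short demands separated by~$W$. Now we apply the ball-growing argument.

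\begin{Lemma}
  \label{grow}
  There is $r\in[R/2,3R/4]$ such that the cost of $W(r)$ is at most
  $$
    384\,c(D_j)\,\frac{h(t)}R\,w(W(r)).
  $$
\end{Lemma}

\begin{proof}
Let $h=h(t)$ and $\sigma=R/(4h)$; by~\eqref{scale}, $\sigma\geq\Delta/(4H)$. For $0\leq i\leq h$, put $r_i=3R/4-i\sigma$ and $U_i=W(r_i)$. Since $g(t)=R$, Proposition~\ref{basic}(b) shows that
$$
  B(t)\subseteq U_0\subseteq U_1\subseteq\dots\subseteq U_h\subseteq X.
$$
Consequently,
$$
  \prod_{i=1}^h\frac{w(U_i)}{w(U_{i-1})}\leq\frac{w(X)}{w(B(t))}<2^h,
$$
and we can fix $i\geq1$ with $w(U_i)\leq2w(U_{i-1})$.

Let $J$ be the set of all $r\in[r_i+\sigma/3,\,r_i+2\sigma/3]$ such that $|g(z)-r|>4\Delta/N$ for every terminal $z\in X$. The excluded part of the segment has measure at most
$$
  \frac{8k\Delta}N=\frac\Delta{48k}\leq\frac\Delta{24H}\leq\frac\sigma6,
$$
so $J$ has measure at least $\sigma/6$. Choose $r\in J$ uniformly at random.

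Suppose that $W(r)$ separates a short demand $q$. Then $r$ lies between two values of $g$ on $\Gamma_q$. By Proposition~\ref{basic}(b) and~\eqref{compare}, all these values are within $4\ell_q$ of $g(u_q)$, so
\begin{equation}
  |g(u_q)-r|\leq4\ell_q\leq\frac\Delta{12H}\leq\frac\sigma3.
  \label{near}
\end{equation}
It follows that $g(u_q)\geq r_i$, that is, $u_q\in U_i$. Moreover, the definition of $J$ gives $\ell_q>\Delta/N>N^{j-1}$, while $\ell_q\leq\Delta\leq N^{j+1}$; hence $q\in D_j$.

By~\eqref{near}, a given short demand is separated with probability at most $8\ell_q/(\sigma/6)=48\ell_q/\sigma$. So the expected cost of $W(r)$ is at most
$$
  \frac{48}\sigma\sum_{q\in D_j,\ u_q\in U_i}c_q\,d(u_q)
  \leq\frac{48}\sigma\,c(D_j)\,w(U_i)
  \leq384\,c(D_j)\,\frac hR\,w(U_{i-1}).
$$
Take $r\in J$ for which the cost does not exceed its expectation. Since $U_{i-1}\subseteq W(r)$, this value is as required.
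\end{proof}

We can now build the tree. Start from the cluster formed by $V$, an arbitrary root $o_*$, and the one-vertex path. As long as some cluster is not final, choose its target by~\eqref{rule}, choose $r$ by Lemma~\ref{grow}, and replace the cluster by the two clusters from Lemma~\ref{split}. We call this a {\em step}; its level is the level of the cluster being split. The process stops after at most $|V|-1$ steps.

In each final cluster, take a tree of $\rho$-shortest paths from the root which contains $P$. It is admissible, since the length of a path is at most twice its reduced length. Joining these trees by Lemma~\ref{split}(iii), we get a spanning tree $T$ of $G$ whose restriction to every cluster of the process is admissible for that cluster.

The cost of a petal $W$ is shared among its deeper terminals. Namely, a terminal $z\in W$ is {\em charged} at this step if
\begin{equation}
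  w\bigl(\{y\in W:d(y)\leq d(z)\}\bigr)\geq\tfrac12w(W),
  \label{median}
\end{equation}
and then its {\em charge} is $h(z)R/d(z)$. Let $A_j(z)$ be the sum of the charges of $z$ over all steps of level~$j$.

\begin{Theorem}
  \label{recurr}
  The tree $T$ satisfies
  $$
    S(T)\leq(4+384H)\,c(D)+6144\sum_jc(D_j)\sum_{z\in K}\mu_j(z)A_j(z).
  $$
\end{Theorem}

\begin{proof}
For a demand $q$, consider the last cluster of the process containing $\Gamma_q$. In this cluster $d(v_q)\leq d(u_q)+\ell_q$, so admissibility gives
$$
  \frac{\dist_T(u_q,v_q)}{\ell_q}\leq\frac{4d(u_q)+4d(v_q)}{\ell_q}\leq4+\frac{8d(u_q)}{\ell_q}.
$$
If the cluster is final, then $d(u_q)=0$. Otherwise its petal separates $q$; if $q$ is not short for this cluster, then $d(u_q)/\ell_q\leq48H$. Hence $S(T)$ is at most $(4+384H)c(D)$ plus 8 times the total cost of the chosen petals.

Consider a step of level $j$ with a petal $W$, and let $W^+$ be the set of terminals charged at it. The remaining terminals of $W$, if there are any, have total weight less than $w(W)/2$, because the deepest of them violates~\eqref{median}. So $w(W)\leq2w(W^+)$, and the rule~\eqref{rule} yields
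$$
  \frac{h(t)}R\,w(W)\leq2\sum_{z\in W^+}\mu_j(z)\,d(z)\,R\,\frac{h(t)}{R^2}
  \leq2\sum_{z\in W^+}\mu_j(z)\,\frac{h(z)R}{d(z)}.
$$
It remains to apply Lemma~\ref{grow} and to sum over all steps; note that $8\cdot384\cdot2=6144$.
\end{proof}

\begin{Remark}
The last computation explains the square in~\eqref{rule}. It leaves the factor $R/d(z)$ in the charge of $z$, and by Lemma~\ref{split}(ii) this factor is at most four times the relative decrease of the depth of $z$ at the same step.
\end{Remark}

\begin{Remark}
For rational data, the construction can be carried out deterministically in polynomial time. The target and the function $g$ are found from shortest-path computations. There are at most $|X|$ distinct petals $W(r)$ with $r\in[R/2,3R/4]$, so one can test the inequality of Lemma~\ref{grow} for each of them.
\end{Remark}

\section{Logarithmic bounds}

In view of Theorem~\ref{recurr}, we have to prove that $A_j(z)=O(\log k)$.

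Fix a terminal $z$ and a level $j$. Number the steps of level $j$ at which $z$ is charged by $1,\dots,m$ in their order; we may assume that $m\geq1$. The objects belonging to the $i$th of these steps are marked by the index $i$: thus we have $X_i$, $W_i$, $R_i$, $\Delta_i$, $\rho_i$, $d_i$, and $w_i$. We also write $B_i$ and $h_i$ for $B(z)$ and $h(z)$ at this step, and put $a_i=d_i(z)$. Then
$$
  A_j(z)=\sum_{i=1}^m\frac{h_iR_i}{a_i}.
$$
Since $z\in W_i$, we have $X_{i+1}\subseteq W_i$ for $i<m$. By Lemma~\ref{split}, the depth of a vertex never increases during the process, and
\begin{equation}
  R_i\leq4(a_i-a_{i+1})\qquad(1\leq i\leq m),
  \label{progress}
\end{equation}
where $a_{m+1}=0$. Proposition~\ref{basic}(a) and~\eqref{scale} give $\Delta_i\geq a_i\geq R_i/2\geq\Delta_i/(2H)$, so
\begin{equation}
  \frac{N^j}{4k}<a_i\leq N^{j+1}\qquad(1\leq i\leq m).
  \label{range}
\end{equation}

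A later cluster containing $z$ need not lie in the ball $B_i$, even if the depth of $z$ in it is small. The condition~\eqref{median} allows us to compare their weights nevertheless.

\begin{Lemma}
  \label{lighter}
  If $1\leq i<i'<i''\leq m$ and $a_{i'}\leq a_i/64$, then $w_{i''}(X_{i''})\leq w_i(B_i)$.
\end{Lemma}

\begin{proof}
All three steps use the same function $\mu_j$. Let $Y=\{y\in W_{i'}:d_{i'}(y)\leq a_{i'}\}$. Since $X_{i''}\subseteq W_{i'}$, the depths do not increase, and $z$ is charged at step $i'$, we have
$$
  w_{i''}(X_{i''})\leq w_{i'}(W_{i'})\leq2w_{i'}(Y).
$$
Every $y\in Y$ satisfies $\rho_{i'}(y,z)\leq d_{i'}(y)+d_{i'}(z)\leq2a_{i'}$. As $X_{i'}\subseteq X_i$, it follows from~\eqref{compare} that
$$
  \rho_i(y,z)\leq\dist_{G(X_{i'})}(y,z)\leq4a_{i'}\leq\frac{a_i}{16}.
$$
Thus $y\in B_i$, and also $d_i(y)\geq\frac{15}{16}a_i\geq2d_{i'}(y)$. Therefore $2w_{i'}(Y)\leq w_i(Y)\leq w_i(B_i)$.
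\end{proof}

\begin{Lemma}
  \label{charges}
  $A_j(z)\leq432H$.
\end{Lemma}

\begin{proof}
For an integer $e\geq0$, let $I_e$ be the set of those $i\in\{1,\dots,m\}$ for which
$$
  2^{-e-1}N^{j+1}<a_i\leq2^{-e}N^{j+1}.
$$
By~\eqref{range}, these classes cover all the indices, and the number $M$ of nonempty classes is at most $\log(8kN)$. Each class consists of consecutive indices, so~\eqref{progress} gives $\sum_{i\in I_e}R_i\leq4\cdot2^{-e}N^{j+1}$, whence $\sum_{i\in I_e}R_i/a_i\leq8$. In every nonempty class choose an index with the largest $h_i$, and let $i_1<\dots<i_M$ be the chosen indices. Then
\begin{equation}
  A_j(z)\leq8\sum_{\nu=1}^Mh_{i_\nu}.
  \label{classes}
\end{equation}

Put $\omega_\nu=w_{i_\nu}(X_{i_\nu})$ for $1\leq\nu\leq M$, and $\omega_\nu=N^j/(4k^2)$ for $\nu>M$. By~\eqref{mu}, all these numbers are at most $2N^{j+1}$. We claim that
$$
  w_{i_\nu}(B_{i_\nu})\geq\omega_{\nu+8}\qquad(1\leq\nu\leq M).
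$$
If $\nu+8>M$, this follows from $w_i(B_i)\geq a_i/k$ and~\eqref{range}. Otherwise, the numbers $e$ of the classes containing $i_\nu$ and $i_{\nu+7}$ differ by at least~7. Hence $a_{i_{\nu+7}}\leq a_{i_\nu}/64$, and the claim follows from Lemma~\ref{lighter} applied to $i_\nu<i_{\nu+7}<i_{\nu+8}$.

Thus $h_{i_\nu}\leq1+\log(\omega_\nu/\omega_{\nu+8})$, and the sum telescopes:
$$
  \sum_{\nu=1}^Mh_{i_\nu}\leq M+\sum_{\nu=1}^8\log\frac{\omega_\nu}{\omega_{M+\nu}}
  \leq9\log(8k^2N)=9\log(3072k^4)\leq54H.
$$
Together with~\eqref{classes}, this proves the lemma.
\end{proof}

This gives the deterministic form of our result.

\begin{Theorem}
  \label{determ}
  For every set $K$ of $k\geq2$ terminals, all numbers $c_q\geq0$, and every vertex $o_*$, the graph $G$ has a spanning tree $T$ such that
  $$
    S(T)\leq2^{24}\log(4k)\,c(D)
  $$
  and $\dist_T(o_*,v)\leq4\dist_G(o_*,v)$ for all $v\in V$.
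\end{Theorem}

\begin{proof}
Take the tree constructed in Section~2. It is admissible for the initial cluster, which gives the second inequality. By Theorem~\ref{recurr}, Lemma~\ref{charges}, and~\eqref{mu},
\[
  S(T)\leq\bigl(4+384H+6144\cdot2\cdot2\cdot432H\bigr)\,c(D)\leq2^{24}H\,c(D).\qedhere
\]
\end{proof}

\begin{Cor}
  Every connected multigraph with $n\geq2$ vertices and positive edge lengths has a spanning tree in which the average stretch of the edges is at most $2^{24}\log(4n)$.
\end{Cor}

\begin{proof}
Loops have zero stretch. Orient the other edges arbitrarily, put $K=V$, and let $c_q$ be the number of edges going from $u_q$ to $v_q$. Each of these edges has length at least $\ell_q$, so the sum of the stretches is at most $S(T)$. Now apply Theorem~\ref{determ}.
\end{proof}

We conclude with the bound announced in the Introduction.

\begin{Theorem}
  \label{main}
  For all $n\geq k\geq2$ we have $s(n,k)\leq2^{24}\log(4k)$. Consequently, $s(n,k)=\Theta(\log k)$ and $s(n)=\Theta(\log n)$. Moreover, for any prescribed vertex $o_*$, the upper bound is achieved by a random spanning tree which always satisfies $\dist_T(o_*,v)\leq4\dist_G(o_*,v)$ for all $v\in V$.
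\end{Theorem}

\begin{proof}
Consider the following finite zero-sum game. One player chooses a spanning tree $T$ satisfying the condition on $o_*$, the other one chooses a demand $q$, and the first player pays $\dist_T(u_q,v_q)/\ell_q$. A mixed strategy of the second player is a family $(c_q)$ with $c(D)=1$. By Theorem~\ref{determ}, each such strategy has a reply with expected payment at most $2^{24}\log(4k)$. By the minimax theorem, the first player has a mixed strategy which guarantees this bound against every demand. This is the required random tree. The matching lower bound is~\eqref{lower}.
\end{proof}

\end{document}
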